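# Necessary and sufficient conditions for the existence of instantaneously complete Yamabe flows

Claude

*Autonomous unpublished manuscript*

We characterise the Riemannian manifolds of dimension $m\geq3$ from which an instantaneously complete Yamabe flow can start. For any conformal metric on any domain in a closed manifold, the condition is an explicit Wiener test, which also determines the maximal time of completeness up to a dimensional factor. The test follows from matching upper and lower pointwise bounds for the fast diffusion equation, valid in the entire subcritical range.

Let $(M,g_0)$ be a smooth, connected, noncompact Riemannian manifold. By a *Yamabe flow from $g_0$* we mean a smooth family of metrics $(g(t))_{t\in[0,T[}$ with

$$\tfrac{\partial}{\partial t}g(t)=-\mathrm R_{g(t)}\,g(t),\qquad g(0)=g_0, \tag{1}$$

where $\mathrm R$ is the scalar curvature. The flow is *instantaneously complete* if $g(t)$ is complete for every $t\in{]0,T[}$. Let $T_*\in[0,\infty]$ be the supremum of all $T$ for which such a flow exists, with $T_*=0$ if there is none.

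On surfaces, Giesen and Topping [8] proved that $T_*$ is always positive and computed it. In dimension $m\geq3$, Schulz showed that $T_*=\infty$ for every conformal metric on hyperbolic space [21], whereas $T_*=0$ for the punctured round sphere [20]. We determine exactly when $T_*>0$. Throughout, $m\geq3$ and, unless stated otherwise,

$$p=\frac{m+2}{m-2},\qquad q=\frac p{p-1}=\frac{m+2}4,\qquad \eta=\frac1{p-1}=\frac{m-2}4,\qquad\gamma=m-2q=\frac{m-2}2 .$$

Let $If=|\cdot|^{2-m}*f$ on $\mathbb R^m$. A function $f\geq0$ is *admissible* for $E\subset\mathbb R^m$ if $If\geq1$ on $E$. The Riesz capacity $\operatorname{cap}(E)$ is the infimum of $\int f^q$ over all admissible $f$. Following Labutin [15], we call a compact set $F$ *thin* at the origin if

$$\int_0^1\Bigl(\frac{\operatorname{cap}(F\cap\overline B_r)}{r^\gamma}\Bigr)^{1/\gamma}\frac{dr}r<\infty .$$

We call a function $a\geq0$ *$s$-light on $X$* if

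$$\int_Ea\,dx\leq s\operatorname{cap}(E)\quad\text{for all Borel sets }E\subset X .$$

Now let $M=N\setminus K$ be a domain in a closed, connected manifold $(N,g_N)$, with $K\neq\emptyset$, and let $g_0=u_0g_N$. For $x\in K$, use normal coordinates centred at $x$. Let $\rho(x)$ be the infimum of all $s>0$ with the following property: there are $r>0$ and a compact set $F\supset K\cap\overline B_r$, thin at $x$, such that $u_0^q$ is $s$-light on $\overline B_r\setminus F$. If there is no such $s$, then $\rho(x)=\infty$.

**Theorem 1** (Wiener test). *Let $g_0=u_0g_N$ be any smooth conformal metric on any domain $M=N\setminus K$ as above, and let $\rho=\inf_{x\in K}\rho(x)$. Then*

$$C^{-1}\rho^{\frac4{m+2}}\leq T_*\leq C\rho^{\frac4{m+2}}$$

*with a constant $C$ depending only on $m$. An instantaneously complete Yamabe flow from $g_0$ exists if and only if $\rho>0$. One defined for all $t\geq0$ exists if and only if $\rho=\infty$.*

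**Corollary 1** (unconditional existence). *The following are equivalent.*

(a) *$K$ is thin at none of its points.*

(b) *Every conformal metric on $M$ starts a global, instantaneously complete Yamabe flow.*

(c) *Some conformal metric of finite volume on $M$ has $T_*>0$.*

*Remark.* Hyperbolic space is conformal to a hemisphere, so the existence statement of [21] is a special case. A closed submanifold of dimension $n$ satisfies (a) exactly when $n>\frac{m-2}2$ (see [15, §1.3]). This recovers the threshold found by Schulz [22] for initial metrics which extend smoothly across $K$. Below that threshold the initial metric decides, and its completeness is not enough.

**Corollary 2** (submanifolds). *Let $K$ be a closed submanifold of dimension $n\leq\frac{m-2}2$ and let $\delta=\operatorname{dist}(\cdot,K)$. Suppose $u_0=\delta^{-2}|\log\delta|^{-\alpha}$ near $K$, so that $g_0$ is complete for $\alpha\leq2$. Let $\alpha_*=0$ if $n<\frac{m-2}2$ and $\alpha_*=1$ if $n=\frac{m-2}2$. Then $T_*=\infty$ for $\alpha<\alpha_*$, $0<T_*<\infty$ for $\alpha=\alpha_*$, and $T_*=0$ for $\alpha>\alpha_*$.*

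Other sufficient conditions for existence are due to An and Ma [3], who assume completeness and curvature bounds, and to Schulz [23], who assumes two-sided bounds on the conformal factor relative to a suitable complete background. The elliptic precursor of Theorem 1 is Labutin's theorem [15]: a domain in the round sphere carries a complete conformal metric of constant negative scalar curvature if and only if (a) holds.

The proof in [21] rests on local bounds for the flow in terms of the infimum and supremum of the initial data. Our main analytic result replaces these by two bounds which match. It holds for every $p>\frac m{m-2}$, with $q=\frac p{p-1}$, $\eta=\frac1{p-1}$ and $\gamma=m-2q>0$. Given initial data $U_0$ and a compact set $X$, define

$$\Theta_s(X)=\inf\{\operatorname{cap}(F)\mid F\subset X\text{ compact},\ U_0^p\text{ is $s$-light on }X\setminus F\},$$

$$P_s(x,R)=\int_0^R\frac{\Theta_s(\overline B_r(x))}{r^{m-2}}\,\frac{dr}r .$$

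The quantity $\Theta_s(X)$ is nondecreasing in $X$ and nonincreasing in $s$.

**Theorem 2** (pointwise estimate). *Let $p>\frac m{m-2}$. Let $\bar g$ be a smooth metric on $\mathbb R^m$ with $\Lambda^{-1}g_{\mathbb E}\leq\bar g\leq\Lambda g_{\mathbb E}$ and $|\partial\bar g|\leq\Lambda/R$. Let $U>0$ be any smooth solution of*

$$\partial_tU^p=\Delta_{\bar g}U \tag{2}$$

*on $\overline B_{4R}(x)\times[0,t]$, and let $U_0=U(\cdot,0)$. Then, with $C=C(m,p,\Lambda)$,*

$$C^{-1}P_{Ct^q}(x,R)\;\leq\; t^{-\eta}\,U(x,t)\;\leq\; C\,P_{t^q/C}(x,R)+CR^{-2\eta}.$$

*Remark.* In this range of exponents, the local mass of the data does not control the solution from above or from below. The local estimates of Bonforte and Vázquez [7] involve higher Lebesgue norms instead. The capacity above appears in Pierre's work on measure data [19]. Theorem 2 is a parabolic counterpart of the elliptic potential estimates of Kilpeläinen and Malý [13], Labutin [14], and Marcus and Véron [17]. For surfaces, a sharp upper bound is due to Topping and Yin [24].

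On a general manifold there is no boundary at which to test. A less explicit, time-independent criterion still holds. Let

$$L=q\bigl(-4\tfrac{m-1}{m-2}\Delta_{g_0}+\mathrm R_{g_0}\bigr),$$

so that $g=U^{p-1}g_0$ has $LU=q\,\mathrm R_gU^p$ and (1) becomes $\partial_tU^p=-LU$. For $\tau>0$, we call a smooth metric $h=V^{p-1}g_0$ a *$\tau$-barrier* if

(i) $\mathrm R_h\geq-1/\tau$,

(ii) $h\geq\tau g_-$ for every conformal metric $g_-$ on $M$ with $\mathrm R_{g_-}=-1$,

(iii) some smooth function $v\geq0$ satisfies $\tau Lv\geq v^p+1-V^p$.

**Theorem 3** (arbitrary manifolds). *A connected, noncompact Riemannian manifold $(M,g_0)$ admits an instantaneously complete Yamabe flow if and only if, for some $\tau>0$, every $\tau$-barrier is complete.*

The idea behind Theorem 2 is to split the initial mass into a light part and a part carried by a set $F$. After a definite time, the light part has contributed its entire Green potential to $\int_0^tU$. The contribution of the other part is comparable to the capacity of $F$. Subtracting the time integrals at two different times cancels the light part exactly. The use of time-integrated potentials is familiar from [19, 24].

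## Proofs of the theorems

Until the end of the proof of Theorem 2, the exponent $p>\frac m{m-2}$ is arbitrary, and $c,C>0$ depend only on $m,p,\Lambda$. Let $r_k=2^{-k}$ and $A_k=\{r_k/2\leq|y|\leq r_k\}$. We use the following facts from potential theory.

**(P1)** [1, Chapters 2 and 5]. The capacity is monotone, countably subadditive, translation invariant and continuous along decreasing sequences of compact sets. It is finite on bounded sets, with $\operatorname{cap}(\lambda E)=\lambda^\gamma\operatorname{cap}(E)$ and $|E|^{\gamma/m}\leq C\operatorname{cap}(E)$. Consequently,

$$\text{a function }0\leq a\leq H\text{ is }CH|X|^{2q/m}\text{-light on }X. \tag{3}$$

**(P2)** For compact $F$, the capacity is comparable to the infimum of $\int|D^2\varphi|^q$ over $\varphi\in C_c^\infty$ with $\varphi\geq1$ on $F$. If $F\subset A_k$ and $\varepsilon>0$, there is $\varphi\in C_c^\infty(\{r_k/4<|y|<2r_k\})$ with $0\leq\varphi\leq1$, with $\varphi=1$ near $F$, and with

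$$\int\bigl(|D^2\varphi|+|\nabla\varphi|^2+r_k^{-1}|\nabla\varphi|\bigr)^q\leq C\operatorname{cap}(F)+\varepsilon .$$

This is Maz'ya's truncation theorem [1, §3.3] combined with the Gagliardo–Nirenberg inequality.

**(P3)** (Maz'ya and Verbitsky [18, Theorem 2.1]; see also [2]). If $b$ is $s$-light on $\mathbb R^m$, then $I((Ib)^p)\leq Cs^{p-1}Ib$ almost everywhere.

**(P4)** [1, §5.1]. The Hausdorff content of a compact set satisfies $\mathcal H^{m-1}_\infty(E)\leq C\operatorname{cap}(E)^{(m-1)/\gamma}$.

We also use that convolution with $(2^{-\beta|k|})_k$ is bounded on $\ell^\sigma(\mathbb Z)$ for all $\beta,\sigma>0$. The first lemma goes back to Landkof and Adams; we include its short proof.

**Lemma 1** (quasi-additivity). *There is $C_0$ such that $\sum_k\operatorname{cap}(E\cap A_k)\leq C_0\operatorname{cap}(E)$ for all $E$. Hence a function which is $s$-light on each $X\cap A_k$ is $C_0s$-light on $X$.*

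*Proof.* Let $f$ be admissible for $E$. Put $\beta=\min\{\gamma/q,m/p\}$ and $e_k=\sum_l2^{-\beta|k-l|}\|f\|_{L^q(A_l)}$. For $|k-l|\geq2$, Hölder's inequality gives on $A_k$

$$I(f1_{A_l})\leq Cr_l^{m/p}\max\{r_k,r_l\}^{2-m}\|f\|_{L^q(A_l)}\leq Cr_k^{-\gamma/q}2^{-\beta|k-l|}\|f\|_{L^q(A_l)} .$$

Since $I1_{A_k}\geq cr_k^2$ on $A_k$, the function $f1_{A_{k-1}\cup A_k\cup A_{k+1}}+Ce_kr_k^{-m/q}1_{A_k}$ is admissible for $E\cap A_k$. Its $L^q$ norm is at most $Ce_k$, and $\sum e_k^q\leq C\int f^q$. □

**Lemma 2** (decomposition). *Let $a\geq0$ be bounded and measurable on a compact set $X$, and let $s>0$. There are a compact set $F\subset X$ and a function $0\leq b\leq a1_F$ such that $a$ is $2s$-light on $X\setminus F$, $b$ is $s$-light on $\mathbb R^m$, and $\int b\geq\frac s4\operatorname{cap}(F)$.*

*Proof.* The operator $I\colon L^q(\mathbb R^m)\to L^1(X)$ is compact. By Fatou's lemma, the functional

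$$f\mapsto s\int f^q+\int_{X\cap\{If<1\}}a$$

therefore has a minimiser $f\geq0$. The set $E=X\cap\{If\geq1\}$ then minimises $s\operatorname{cap}(E)+\int_{X\setminus E}a$ among Borel subsets of $X$. Comparison with $E\cup E'$, for $E'\subset X\setminus E$, shows that $a$ is $s$-light on $X\setminus E$.

Next let $b_*$ minimise the convex functional $\frac1p\int(Ib)^p-s^{p-1}\int b$ over $0\leq b\leq a1_E$. The functional is finite because $p(m-2)>m$. With $f_*=(Ib_*)^{p-1}$, the first variation gives, almost everywhere,

$$If_*\leq s^{p-1}\ \text{ on }\{b_*>0\},\qquad If_*\geq s^{p-1}\ \text{ on }\{b_*<a1_E\}.$$

Thus, for every Borel set $E'$,

$$\int\bigl(I(b_*1_{E'})\bigr)^p\leq\int f_*\,I(b_*1_{E'})\leq s^{p-1}\int_{E'}b_* . \tag{4}$$

If $f'$ is admissible for $E'$, then $\int_{E'}b_*\leq\|f'\|_q\|I(b_*1_{E'})\|_p$. Together with (4), this shows that $b_*$ is $s$-light.

Let $E_1=E\cap\{If_*\geq s^{p-1}\}$. By (4), $\operatorname{cap}(E_1)\leq s^{-p}\int f_*^q\leq s^{-1}\int b_*$. Moreover, $b_*=a$ almost everywhere on $E\setminus E_1$. The minimality of $E$ yields

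$$s\operatorname{cap}(E)\leq s\operatorname{cap}(E_1)+\int_{E\setminus E_1}a\leq2\int b_* .$$

Finally, choose a compact set $F\subset E$ with $|E\setminus F|$ so small that $\int_Fb_*\geq\frac12\int b_*$ and, by (3), $a$ is $s$-light on $E\setminus F$. Take $b=b_*1_F$. □

**Lemma 3** (flows on bounded domains). *Let $\overline D$ be a compact, connected Riemannian manifold with nonempty boundary, and let $\mathcal L=-\Delta+\kappa$ with $\kappa$ smooth. Let $U_0>0$ be smooth with $\mathcal LU_0=0$ near $\partial D$. Then $\partial_tU^p=-\mathcal LU$ has a smooth positive solution on $\overline D\times[0,\infty[$ with initial and boundary values $U_0$, and*

$$t\mapsto t^{-\eta}U(x,t)\ \text{ is nonincreasing.} \tag{5}$$

*Proof.* For large $H$, the function $(H+Ht)^\eta$ is a supersolution. The solution $\psi>0$ of $\Delta\psi=\|\kappa\|_\infty\psi$ with boundary value $1$ gives stationary subsolutions $\varepsilon\psi$. The equation is therefore uniformly parabolic on finite time intervals. All compatibility conditions hold, so existence follows from [16, Chapter V].

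For (5) we use the scaling argument of Bénilan and Crandall [6]. If $\lambda>1$, then $\lambda^{-\eta}U(x,\lambda t)$ is a solution with smaller initial and boundary values, and so lies below $U$. □

In the next two lemmata, $R=1$, $B=B_4$, $\Delta=\Delta_{\bar g}$, and $U>0$ is a smooth solution of (2) on $\overline B$. The function $W(\cdot,t)=\int_0^tU\,dt'$ satisfies

$$(\partial_tW)^p-\Delta W=U_0^p . \tag{6}$$

Let $G$ be the Dirichlet Green operator of $-\Delta$ on $B$, and let $\Gamma$ be its kernel with pole at $0$. By [10], $\Gamma$ is comparable to $|y|^{2-m}$ on $B_2$, where also $|\nabla\Gamma|\leq C\Gamma/|y|$. The kernel of the Green operator $G_\infty$ of $(\mathbb R^m,\bar g)$ is comparable to that of $I$.

**Lemma 4** (lower bound for the time integral). *There is $C_1$ with the following property. If $0\leq b\leq U_0^p1_{\overline B_1}$ is $s$-light and $U$ exists on $[0,T]$ with $T^q\geq C_1s$, then $W(\cdot,T)\geq Gb$.*

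*Proof.* Mollification preserves $s$-lightness. After mollifying and multiplying by a factor close to $1$, we may assume that $b\not\equiv0$ is smooth and compactly supported, with $b<U_0^p$ on $\overline B$.

Let $w=G_\infty b$. By (P3), $G_\infty(w^p)\leq Cs^{p-1}w$. Hence $v=w+(Cs^{p-1})^{-1}G_\infty(w^p)$ satisfies

$$Gb\leq w\leq v\leq2w,\qquad-\Delta v\geq cs^{1-p}v^p .$$

Let $\theta(t)=(1-t/T)^q$, so that $(-\theta')^p=(q/T)^p\theta$. For $C_1$ large, the function $\underline W=Gb-\theta v$ satisfies

$$(\partial_t\underline W)^p-\Delta\underline W\leq b+\bigl((q/T)^p-cs^{1-p}\bigr)\theta v^p\leq b<U_0^p .$$

On the parabolic boundary, $\underline W\leq0\leq W$. At a positive maximum of $\underline W-W$ we would have $\partial_t\underline W\geq\partial_tW>0$ and $\Delta\underline W\leq\Delta W$, contradicting (6). Hence $W(\cdot,T)\geq\underline W(\cdot,T)=Gb$. □

**Lemma 5** (upper bound for the time integral). *For $k\geq0$, let $F_k\subset A_k$ be compact, with all but finitely many empty. Put*

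$$F=\bigcup_kF_k,\qquad S=\sum_kr_k^{2-m}\operatorname{cap}(F_k).$$

*Let $U$ exist on $[0,2]$ and let $b\geq0$ be bounded and measurable. Assume one of the following.*

(a) *$F_0=A_0$, $b\geq U_0^p$ on $B_1\setminus F$, and $\delta=0$.*

(b) *$b\geq U_0^p$ on $B\setminus F$, and $U\leq\delta$ on $\partial B\times[0,2]$.*

*Then $W(0,1)\leq Gb(0)+3\delta+CS$.*

*Proof.* The function $Z=W-Gb-3\delta$ is increasing in time and initially nonpositive. On an open set where $b\geq U_0^p$, equation (6) and Kato's inequality give $\Delta Z_+\geq U^p1_{\{Z>0\}}$ in the sense of distributions. Note that $\int_0^2U1_{\{Z>0\}}\,dt=Z_+(\cdot,2)$. By Jensen's inequality, $Y=\frac12\int_0^2Z_+\,dt$ satisfies

$$\Delta Y\geq\bigl(\tfrac12Z_+(\cdot,2)\bigr)^p\geq2^{-p}Y^p$$

on that set. In case (a), redefine $Y=0$ outside $\overline B_1$. In both cases, the inequality now holds on $B\setminus F$, and $Y$ vanishes near $\partial B$. Since $Z(0,1)\leq2Y(0)$, it suffices to prove $Y(0)\leq CS$.

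We use the test function method of Baras and Pierre [5], as in [14]. For each nonempty $F_k$ take $\varphi_k$ from (P2), and put $\chi=\prod_k(1-\varphi_k)$ and $\zeta=\chi^{2q}$. Then $\zeta=0$ near $F$, and $\zeta=1$ near $0$ and outside $B_2$. Testing with $\zeta\Gamma$ and using $\chi^{2q-2}=\zeta^{1/p}$ gives

$$\begin{aligned}Y(0)+2^{-p}\int\zeta\Gamma Y^p&\leq\int Y\bigl(\Gamma\Delta\zeta+2\langle\nabla\Gamma,\nabla\zeta\rangle\bigr)\\&\leq C\int\Gamma\,Y\zeta^{1/p}\Bigl(|D^2\chi|+|\nabla\chi|^2+\frac{|\nabla\chi|}{|y|}\Bigr).\end{aligned}$$

By Young's inequality, the term containing $Y^p$ can be absorbed on the left. The supports of the $\varphi_k$ have bounded overlap, and $\Gamma\leq Cr_k^{2-m}$ on the $k$-th support. Hence (P2) yields $Y(0)\leq CS$ as $\varepsilon\to0$. □

*Proof of Theorem 2.* The statement is invariant under translations and under the scalings $U\mapsto\lambda^{2\eta}U(\lambda y,t)$ and $U\mapsto\lambda^{-\eta}U(y,\lambda t)$. We may thus assume $x=0$ and $R=t=1$. By (3), for any fixed $s$ the function $U_0^p$ is $s$-light on $A_k$ once $k$ is large. We take $F_k=\emptyset$ for these $k$.

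*Upper bound.* Choose smooth data $\tilde U_0\geq U_0$ which equal $U_0$ on $\overline B_1$ and equal a constant larger than $\max U$ near $\partial B$. The solution $\tilde U$ given by Lemma 3 lies above $U$. Let $\tilde W$ be its time integral.

Fix $s=2^{-q}/(C_0C_1)$ and let $F_0=A_0$. For $k\geq1$, choose $F_k\subset A_k$ such that $U_0^p$ is $s$-light on $A_k\setminus F_k$ and $\operatorname{cap}(F_k)\leq\Theta_s(\overline B_{r_k})+r_k^m$. Then $S\leq C+CP_s(0,1)$.

By Lemma 1, $b=U_0^p1_{B_1\setminus F}$ is $C_0s$-light. Lemmata 4 and 5(a) give

$$\tilde W(0,\tfrac12)\geq Gb(0),\qquad\tilde W(0,1)\leq Gb(0)+CS .$$

Subtracting and using (5), we obtain

$$U(0,1)\leq\tilde U(0,1)\leq C\int_{1/2}^1\tilde U(0,t')\,dt'\leq CS .$$

*Lower bound.* Let $s\geq1$ be a constant to be fixed. Apply Lemma 2 to $U_0^p$ on each $A_k$, $k\geq0$, to obtain sets $F_k$ and functions $b_k$. For large $k$ we take $F_k=\emptyset$ and $b_k=0$. Let

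$$b'=U_0^p1_{\overline B_1\setminus F},\qquad b''=\sum_kb_k .$$

Then $b'+b''\leq U_0^p$ almost everywhere, and $b'+b''$ is $3C_0s$-light. Moreover, $Gb''(0)\geq csS$.

For small $0<\delta<\min U$, choose smooth data $0<\tilde U_0\leq U_0$ which equal $U_0$ on $\overline B_1$ and equal $\delta$ outside $B_{1+\delta}$. The global solution $\tilde U$ from Lemma 3 lies below $U$ up to time $1$. Lemma 4 with $T=1+(3C_0C_1s)^{1/q}$ gives

$$\tilde W(0,T)\geq Gb'(0)+csS .$$

Lemma 5(b) with $b=b'+\tilde U_0^p1_{B\setminus\overline B_1}$ gives

$$\tilde W(0,1)\leq Gb'(0)+CS+o(1)\qquad\text{as }\delta\to0 .$$

Here $c$ and $C$ do not depend on $s$. Fix $s$ such that $cs\geq C+1$. By (5),

$$S-o(1)\leq\int_1^T\tilde U(0,t')\,dt'\leq T^q\,\tilde U(0,1)\leq T^q\,U(0,1).$$

Finally, Lemma 1 shows that $\Theta_{2C_0s}(\overline B_{r_k})\leq\sum_{l\geq k}\operatorname{cap}(F_l)$. Therefore

$$P_{2C_0s}(0,1)\leq C\sum_{k\geq0}r_k^{2-m}\sum_{l\geq k}\operatorname{cap}(F_l)\leq CS,$$

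and the claim follows as $\delta\to0$. □

From now on $p=\frac{m+2}{m-2}$. We first explain how Theorem 2 applies to the Yamabe flow. Near any point $x$ of a manifold $(N,g_N)$ there is a function $\psi>0$ with $\psi(x)=1$ such that $\psi^{p-1}g_N$ is scalar flat. It is obtained by solving a linear Dirichlet problem on a small ball.

If $ug_N$ is a Yamabe flow, then $U=u^\eta/\psi$ solves (2), where $\bar g$ is a dimensional multiple of $\psi^{p-1}g_N$. Take a sufficiently small normal coordinate ball, on which $\frac12\leq\psi\leq2$, and extend $\bar g$ to $\mathbb R^m$. For all small $R$, Theorem 2 then applies with $\Lambda$ depending only on $m$. Replacing $U_0^p$ by the comparable function $u_0^q$ in the definition of $\Theta_s$ only changes the constant $C$. We call such a coordinate ball a *good chart* at $x$.

The following consequence extends Lemmata 5 and 7 of [21] to any background, up to constants.

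**Lemma 6** (local bounds). *Let $X$ be a compact subset of an open set $O\subset(N,g_N)$. There is $C=C(X,O,g_N)$ such that every Yamabe flow $ug_N$ on $O$ with $a\leq u(\cdot,0)\leq H$ satisfies on $X$*

$$u(\cdot,t)\leq C(H+t),\qquad\text{and}\qquad u(\cdot,t)\geq a/C\ \text{ if }t\leq a/C .$$

*Proof.* We work in good charts with a fixed $R$. By (3), $\Theta_{t^q/C}(\overline B_r)=0$ if $r^2\leq ct/H$. For all $r$ it is at most $Cr^\gamma$. Hence $P_{t^q/C}\leq C(H/t)^\eta$, which gives the upper bound.

Suppose $r^2\geq C't/a$ with $C'$ large. If $u_0^q$ is $Ct^q$-light on $\overline B_r\setminus F$, then $|\overline B_r\setminus F|\leq\frac12|B_r|$. By (P1), it follows that $\Theta_{Ct^q}(\overline B_r)\geq cr^\gamma$. Hence $P_{Ct^q}\geq c(a/t)^\eta$ as long as $4C't/a\leq R^2$. □

For a Yamabe flow, (5) says that $g(t)/t$ is nonincreasing, or equivalently $\mathrm R_{g(t)}\geq-1/t$. If $ug_N$ has scalar curvature at least $-1/t$, then $w=\min\{u^\eta,1\}$ satisfies $-\Delta w+\lambda w\geq0$ weakly, where $\lambda$ depends locally only on $g_N$ and on a lower bound for $t$. The weak Harnack inequality [9, Theorem 8.18] then gives the following principle.

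**(H)** For such metrics on a connected manifold, a positive lower bound for $u$ on one ball implies a positive lower bound on every compact set.

**Lemma 7** (compactness). *Let $M_j$ be open sets increasing to $M$. Let $g_j$ be Yamabe flows on $M_j\times[0,t_1]$ from $g_0$ with $\mathrm R_{g_j(t)}\geq-1/t$. If $g_j(t_1)\geq cg_0$ on a fixed ball for all large $j$, then a subsequence converges locally smoothly to a Yamabe flow on $M\times[0,t_1]$.*

*Proof.* On each compact set, Lemma 6 gives upper bounds, and lower bounds for small times. For the remaining times, lower bounds follow from (H) and $g_j(t)\geq\frac t{t_1}g_j(t_1)$. De Giorgi–Nash–Moser and Schauder estimates [16] now apply up to the initial time, as in the proof of [21, Theorem 1]. □

Let $D_j$ be an exhaustion of $M$ by smooth domains with $\overline D_j\subset D_{j+1}$ compact. By Aviles and McOwen [4], there are functions $Y_j>0$ on $D_j$ such that $Y_j^{p-1}g_0$ has scalar curvature $-1$ and $Y_j\to\infty$ at $\partial D_j$. By the maximum principle they decrease to a solution $Y\geq0$ of $LY=-qY^p$, which is either positive or identically zero. For the same reason, $Y^{p-1}g_0$ dominates every conformal metric on $M$ with scalar curvature $-1$.

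The next lemma is the analogue of the maximally stretched flow of [8, 20].

**Lemma 8** (maximal flow). *There is a Yamabe flow $(\hat g(t))_{t\in[0,\hat T[}$ from $g_0$, with $\hat T>0$, such that*

$$\mathrm R_{\hat g(t)}\geq-1/t,\qquad\hat g(t)\geq tY^{p-1}g_0 .$$

*Every Yamabe flow $(g(t))_{t\in[0,T[}$ from $g_0$ satisfies $T\leq\hat T$ and $g\leq\hat g$.*

*Proof.* Apply Lemma 3 to the operator $L$ on $D_{j+2}$. We choose initial data which equal $1$ on $D_j$, are at least $1$ on $D_{j+1}$, equal a constant $H_j$ on a fixed neighbourhood of $\partial D_{j+1}$, and are annihilated by $L$ near $\partial D_{j+2}$. Call the solution $U_j$.

By Lemma 6, all Yamabe flows from $g_0$ obey a common upper bound on $\partial D_{j+1}$ up to time $j$. By the same lemma, if $H_j$ is large, then $U_j$ exceeds both this bound and $(j+1)^\eta Y$ on $\partial D_{j+1}\times[0,j]$. By comparison, on $D_{j+1}\times[0,j]$ the function $U_j$ dominates all those flows. It also dominates $(t+\varepsilon)^\eta Y$ for small $\varepsilon>0$.

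Lemma 6 verifies the hypothesis of Lemma 7 for some small $t_1$. Hence the supremum $\hat T$ of all existence times of flows from $g_0$ is positive. For any $t_1<\hat T$, a flow existing up to time $t_1$ supplies the required lower bound. A diagonal subsequence converges to the desired flow. □

In particular, $\hat g(t)$ is complete for $0<t<T_*$. For the upper bound on $T_*$ we need a curve of finite length. As in [15], we find it by averaging. For a compact set $F$, let

$$Q_F(y)=\int_0^\infty\operatorname{cap}(F\cap\overline B_r(y))\,r^{1-m}\,dr .$$

**Lemma 9** (short segments). *Let $F\subset\overline B_1$ be thin at $0$. There are a unit vector $\omega$ and $\varepsilon>0$ such that $r\omega\notin F$ for $0<r\leq\varepsilon$ and $\int_0^\varepsilon Q_F(r\omega)^{1/\gamma}dr<\infty$.*

*Proof.* For $k\geq0$, let $F_k=F\cap A_k$ and $d_k=r_k^{-\gamma}\operatorname{cap}(F_k)+2^{-k}$. Thinness gives $\sum d_k^{1/\gamma}<\infty$. Choose $f_k$ admissible for $F_k$ with $\int f_k^q\leq d_kr_k^\gamma$. The open set $O_k=\{If_k>2^{1-m}\}$ contains $F_k$ and has capacity at most $Cd_kr_k^\gamma$.

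Let $y\notin O_k$. On $\overline B_r(y)$, the part of $f_k$ outside $B_{2r}(y)$ has potential at most $2^{m-2}If_k(y)\leq\frac12$. Thus $2f_k1_{B_{2r}(y)}$ is admissible for $F_k\cap\overline B_r(y)$. Integrating in $r$ gives

$$Q_{F_k}(y)\leq CI(f_k^q)(y).$$

If instead $y\in A_l$ with $|k-l|\geq2$, then directly

$$Q_{F_k}(y)\leq Cd_kr_k^\gamma\max\{r_k,r_l\}^{2-m}=Cr_l^{-\gamma}2^{-\gamma|k-l|}d_k .$$

For $l\geq1$, let $E_l=A_l\cap(O_{l-1}\cup O_l\cup O_{l+1})$. Since $1/\gamma<\frac m{m-2}$, the mean of $(I(f_k^q))^{1/\gamma}$ over $A_l$ is at most $C(r_l^{2-m}\int f_k^q)^{1/\gamma}$. Using $Q_F\leq\sum_kQ_{F_k}$, we obtain

$$\sum_{l\geq1}\int_{A_l\setminus E_l}\frac{Q_F^{1/\gamma}}{|y|^{m-1}}\,dy\leq C\sum_{l\geq1}\Bigl(\sum_k2^{-\gamma|k-l|}d_k\Bigr)^{1/\gamma}<\infty .$$

By (P4), the radial projection of $E_l$ to the unit sphere has measure at most $C(d_{l-1}+d_l+d_{l+1})^{(m-1)/\gamma}$. These numbers are summable, so almost every ray meets only finitely many of the sets $E_l$. By Fubini's theorem, almost every $\omega$ has the required properties. □

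*Proof of Theorem 1.* Constants in relations between $s$ and $t$ depend only on $m$. Recall that lengths are measured by the factor $u^{1/2}$, which in a good chart is comparable to $U^{1/\gamma}$.

*Step 1: the upper bound for $T_*$.* Let $x\in K$ and $s>\rho(x)$. Consider any Yamabe flow from $g_0$ which exists at a time $t$ with $t^q\geq Cs$, where $C$ is large. We show that $g(t)$ is incomplete.

Take $r$ and $F\subset\overline B_r$ as in the definition of $\rho(x)$, with $r$ so small that $\overline B_{2r}$ lies in a good chart. For small $\varepsilon>0$, let

$$O_\varepsilon=\{y\in B_r\mid\operatorname{dist}(y,F\cup\partial B_r)>\varepsilon\}.$$

The closure of this set is compact in $M$. For large $H$, choose smooth data $\tilde U_0>0$ on $\overline B_{2r}$ with

$$\tilde U_0=U_0\text{ on }O_{3\varepsilon},\qquad\tilde U_0\geq U_0\text{ on }O_\varepsilon,\qquad\tilde U_0=H\text{ outside }O_{2\varepsilon}.$$

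Let $\tilde U$ be the solution of (2) given by Lemma 3. By Lemma 6, $\tilde U\geq U$ on $\partial O_\varepsilon\times[0,t]$ if $H$ is large enough. Hence $\tilde U\geq U$ on $O_\varepsilon\times[0,t]$.

Fix $y\in B_{r/4}\setminus F$ and apply Theorem 2 to $\tilde U$ at $y$ with $R=r/4$. For $r'\leq R$, the compact set $\overline B_{r'}(y)\setminus O_{3\varepsilon}$ is a competitor in the definition of $\Theta_{t^q/C}(\overline B_{r'}(y))$. As $\varepsilon\to0$, these sets decrease to $F\cap\overline B_{r'}(y)$, and they are empty when $r'$ and $\varepsilon$ are small. Dominated convergence gives

$$U(y,t)\leq Ct^\eta\bigl(Q_F(y)+r^{-2\eta}\bigr).$$

By Lemma 9, there is a segment in $M$ which converges to $x$ and has finite $g(t)$-length. Therefore $T_*\leq C\rho^{1/q}$.

*Step 2: divergence of a Wiener integral.* Suppose $\rho>0$ and fix $0<s<\rho/C_0$. For $x\in K$ and small $r$, let $\Theta^*(r)$ be the infimum of $\operatorname{cap}(F)$ over compact sets $F$ such that $K\cap\overline B_r\subset F\subset\overline B_r$ and $u_0^q$ is $s$-light on $\overline B_r\setminus F$. We claim that, for every small $r_*>0$,

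$$\int_0^{r_*}\Theta^*(r)^{1/\gamma}\,\frac{dr}{r^2}=\infty . \tag{7}$$

Suppose not. Then for all large $k$ there are compact sets $F_k$ with $K\cap A_k\subset F_k\subset A_k$, such that $u_0^q$ is $s$-light on $A_k\setminus F_k$ and the numbers $d_k=r_k^{-\gamma}\operatorname{cap}(F_k)$ satisfy $\sum d_k^{1/\gamma}<\infty$. The set $F=\{0\}\cup\bigcup_kF_k$ is compact, and

$$r_k^{-\gamma}\operatorname{cap}(F\cap\overline B_{r_k})\leq\sum_{l\geq k-1}2^{-\gamma(l-k)}d_l .$$

Thus $F$ is thin at $x$. Lemma 1 gives $\rho(x)\leq C_0s<\rho$, a contradiction.

*Step 3: approximation on $N$.* Choose smooth functions $u_{0,j}>0$ on $N$ which equal $u_0$ where $\operatorname{dist}(\cdot,K)\geq2/j$ and equal $j^3$ where $\operatorname{dist}(\cdot,K)\leq1/j$. Let $\Theta^j_s$ be defined using $u_{0,j}^q$. We claim that, for each $x\in K$ and each small $r$,

$$\Theta^*(r)\leq(1+2^q)\liminf_{j\to\infty}\Theta^j_s(\overline B_{2r}). \tag{8}$$

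Let $F$ be a competitor for $\Theta^j_s(\overline B_{2r})$. Then $(F\cup\{\operatorname{dist}(\cdot,K)\leq2/j\})\cap\overline B_r$ is a competitor for $\Theta^*(r)$. By (P1),

$$\Theta^*(r)\leq\operatorname{cap}(F)+\operatorname{cap}(K\cap\overline B_r)+o(1)\qquad\text{as }j\to\infty .$$

For $z\in K\cap\overline B_r$, lightness gives $j^{3q}|B_{1/(2j)}(z)\setminus F|\leq Csj^{-\gamma}$. Since $3q+\gamma>m$, the set $F$ fills at least half of each of these balls when $j$ is large. Consequently, if $f$ is admissible for $F$, then twice the moving average of $f$ over balls of radius $1/(2j)$ is admissible for $K\cap\overline B_r$. Hence $\operatorname{cap}(K\cap\overline B_r)\leq2^q\operatorname{cap}(F)$, and (8) follows.

*Step 4: the lower bound for $T_*$.* Let $u_jg_N$ be the Yamabe flow on $N$ starting from $u_{0,j}g_N$ [11], with maximal existence time $T_j$. By the maximum principle, its scalar curvature is at least $-1/t$ and $u_j$ grows at most linearly in time. The flow continues as long as $u_j$ stays bounded away from zero.

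Let $t_1=(s/C)^{1/q}$, with $C$ large. In a good chart at $x\in K$, apply Theorem 2 with $R=4r$ at points $y\in\overline B_r$. Note that $\overline B_{2r}\subset\overline B_{3r}(y)$. By (8), for all $j$ large enough depending on $x,r,s$,

$$u_j(\cdot,t)^\eta\geq c\,t^\eta r^{2-m}\Theta^*(r)\quad\text{on }\overline B_r,\quad\text{whenever }t\leq t_1\text{ and }t<T_j . \tag{9}$$

Fix one choice of $x$ and $r$ with $\Theta^*(r)>0$, which is possible by (7). If $T_j\leq t_1$ for a large $j$, then (9) and (H) would bound $u_j$ away from zero on $N\times[T_j/2,T_j[$, which is impossible. Hence $T_j>t_1$. Using (9) and (H) once more, we get $u_j(\cdot,t_1)\geq c'>0$ on $N$, uniformly for large $j$.

By Lemma 7, a subsequence converges to a Yamabe flow $g=ug_N$ from $g_0$ on $M\times[0,t_1]$. It satisfies $g(t_1)\geq c'g_N$. Therefore a divergent curve of finite $g(t_1)$-length would converge to some point $x\in K$. In a good chart at that point, (9) gives

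$$u(y,t_1)^{1/2}\geq c\,t_1^{1/2}\,\Theta^*(|y|)^{1/\gamma}|y|^{-2}.$$

By (7), the curve has infinite length, a contradiction. So $g(t_1)$ is complete, and so is $g(t)\geq\frac t{t_1}g(t_1)$ for $0<t\leq t_1$.

Letting $s\to\rho/C_0$ proves $T_*\geq C^{-1}\rho^{1/q}$. If $\rho=\infty$, the maximal flow of Lemma 8 is global and instantaneously complete. □

*Proof of Corollary 1.* If (a) holds, then $\rho=\infty$ for every $u_0$, which gives (b). Clearly (b) implies (c). Now suppose that $K$ is thin at $x$ and $g_0$ has finite volume. Hölder's inequality and (P1) give, for $E\subset\overline B_r\setminus K$,

$$\int_Eu_0^q\leq\Bigl(\int_{\overline B_r\setminus K}u_0^{m/2}\Bigr)^{2q/m}|E|^{\gamma/m}\leq o(1)\operatorname{cap}(E)\qquad\text{as }r\to0 .$$

Thus $\rho(x)=0$ and $T_*=0$. □

*Proof of Corollary 2.* It suffices to prove $c\leq\rho(x)\leq C$ on $K$ when $\alpha=\alpha_*$. Other values of $\alpha$ multiply $u_0$ by a factor tending to $0$ or $\infty$ at $K$.

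Flatten $K$ locally. Its codimension is at least $2q$, with equality exactly when $n=\gamma$. Hardy's inequality in the normal variables, in its logarithmic form if $n=\gamma$, gives

$$\int u_0^q|\varphi|^q\leq C\int\delta^{-q}|\nabla\varphi|^q\leq C\int|D^2\varphi|^q$$

for $\varphi$ supported in a small ball. By (P2), $u_0^q$ is $C$-light near $x$. Since $K$ has capacity zero, $\rho(x)\leq C$.

For the lower bound we exhibit sets $E_r\subset B_r$ with $\int_{E_r}u_0^q\geq c\operatorname{cap}(E_r)$.

- If $n<\gamma$, take $E_r=B_r$. Then $\int_{E_r}u_0^q$ is comparable to $r^\gamma$.
- If $n=\gamma$, take $E_r=B_r\cap\{\delta<r^2\}$. Then $\int_{E_r}u_0^q$ is comparable to $r^\gamma|\log r|^{1-q}$. A logarithmic cutoff between $\delta=r^2$ and $\delta=r$ shows that $\operatorname{cap}(E_r)\leq Cr^\gamma|\log r|^{1-q}$.

Suppose $u_0^q$ is $\frac c2$-light off $F$ near $x$. Then

$$C\operatorname{cap}(F\cap\overline B_r)\geq\int_{E_r\cap F}u_0^q\geq\tfrac12\int_{E_r}u_0^q .$$

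Since $(q-1)/\gamma=\frac12$, the set $F$ is not thin at $x$ in either case. Hence $\rho(x)\geq\frac c2$. □

*Proof of Theorem 3.* Write $\hat g=U^{p-1}g_0$ for the maximal flow. Suppose first that every $\tau$-barrier is complete, and let $0<t<\min\{\hat T,\tau/2\}$. By Lemma 8, the metric $h=\frac\tau t\hat g(t)=V^{p-1}g_0$ satisfies (i) and (ii). Moreover, $V^p\geq2U(\cdot,t)^p$. Let

$$v=\frac1\tau\int_0^t\Bigl(1+\frac{t'}t\Bigr)U(\cdot,t')\,dt'\leq\frac1t\int_0^tU\,dt' .$$

Integrating by parts in time, in the manner of Herrero and Pierre [12], and using Jensen's inequality, we find

$$\tau Lv=1-2U(\cdot,t)^p+\frac1t\int_0^tU^p\,dt'\geq1-V^p+v^p .$$

So $h$ is a $\tau$-barrier. Hence $\hat g(t)$ is complete for all small $t>0$.

For the converse, let $h=V^{p-1}g_0$ be a $\tau$-barrier with $2q\tau<\hat T$. We prove that

$$\hat g(2q\tau)\leq Ch \tag{10}$$

with $C$ depending only on $m$. It follows that every $\tau$-barrier is complete when $2q\tau<T_*$.

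By rescaling, we may assume $\tau=1$. Condition (ii) gives $V\geq Y$. On $D_j$, let $V_j=V+Y_j-Y\geq V$. By (i) and convexity,

$$LV_j\geq-q(V^p+Y_j^p-Y^p)\geq-qV_j^p .$$

By (iii), $Lv\geq v^p+1-V_j^p$. Since $V_j\to\infty$ at $\partial D_j$, the first contact in each of the two comparisons below can only occur in the interior.

Let $\beta(t)=e^{(q+2)t}$, so that $(\beta')^p>1+q\beta$. The function $W=\int_0^tU\,dt'$ satisfies $U^p+LW=1$. We claim that

$$W<v+\beta V_j\qquad\text{on }D_j\times[0,2q].$$

This holds initially. At a first point of contact we would have $U\geq\beta'V_j$ and $LW\geq Lv+\beta LV_j$. This gives the contradiction

$$1=U^p+LW\geq1+\bigl((\beta')^p-1-q\beta\bigr)V_j^p>1 .$$

Next, for $t\in[0,q]$, let

$$\Phi=W(\cdot,2q)-W(\cdot,t),\qquad\theta=(1-t/q)^q,\qquad\sigma=\beta(2q+t).$$

Then $-\theta'=\theta^{1/p}$ and $L\Phi=U^p-U(\cdot,2q)^p<U^p$. By the previous claim, $\Phi<\theta v+\sigma V_j$ at $t=0$. At a first point of contact, comparing time derivatives gives $\theta^{1/p}v\geq U+\sigma'V_j$. Comparing spatial derivatives then gives

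$$L\Phi\geq\theta Lv+\sigma LV_j\geq\theta v^p-(1+q\sigma)V_j^p\geq U^p+\bigl((\sigma')^p-1-q\sigma\bigr)V_j^p>U^p,$$

which is impossible. Taking $t=q$ and letting $j\to\infty$, we obtain

$$\int_q^{2q}U\,dt\leq\beta(3q)\,V .$$

By (5), $U(\cdot,t)\geq2^{-\eta}U(\cdot,2q)$ for $t\in[q,2q]$. This proves (10). □
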